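# Rigid tensor categories of weight modules in arbitrary rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $V$ be a simple, self-dual, finitely strongly generated vertex operator algebra with a Heisenberg subalgebra. Suppose that the Hamiltonian reduction of its associated variety by the corresponding torus is a point. We prove that finitely generated weight $V$-modules have finite length and form a rigid braided tensor category, even when the Heisenberg zero modes may act non-semisimply. The theorem applies to $L_k(\mathfrak{sl}_2)$ at admissible levels, to $L_k(\mathfrak{sl}_3)$ and $L_k(\mathfrak{sp}_{2n})$ at admissible levels with denominator $2$, and to the admissible subregular $W$-algebras of types $A$ and $B$.

## 1. Introduction

### Previous results

Let $k$ be admissible for $\mathfrak{sl}_2$. The category of finitely generated weight $L_k(\mathfrak{sl}_2)$-modules is locally finite by Arakawa–Creutzig–Kawasetsu [ACK], and is a braided tensor category by Creutzig [Cr1]. Creutzig–McRae–Yang [CMY1] and Nakano–Orosz Hunziker–Ros Camacho–Wood [NORW] proved that it is ribbon. Its fusion rules are known [Cr2, NORW], and Creutzig–Lentner [CL] have identified it with a category built from quantum $\mathfrak{sl}_{2|1}$.

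Rigid categories of weight modules are also known for the $\beta\gamma$-system [AW], and for the subregular $W$-algebra of $\mathfrak{sl}_n$ at the two levels $-n+\frac{n}{n+1}$ and $-n+\frac{n+1}{n}$ [CMY2]. These results all rely on explicit classifications of modules.

There are two recent general theorems. Huang [Hu] showed that $C_1$-cofinite modules always form a braided monoidal category. McRae [McR], building on Etingof–Penneys [EP], proved a rigidity criterion for pivotal braided r-categories. It shows that Huang's category is rigid for a simple self-dual algebra, provided the category is closed under contragredients.

Weight modules, however, are usually neither $C_1$-cofinite nor lower bounded. In higher rank, even the existence of a tensor structure on them has remained open outside special cases.

### New results

We make three assumptions.

**(V1)** $V=\bigoplus_{\Delta\in\frac12\mathbb Z_{\ge0}}V_\Delta$ is a simple, finitely strongly generated, purely even vertex operator algebra, with $V_0=\mathbb C\mathbf 1$ and $L(1)V_1=0$.

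**(V2)** $\mathfrak h\subset V_1$ is a subspace on which $h_{(0)}h'=0$ and the form $h_{(1)}h'$ is nondegenerate. The operators $h_{(0)}$ act semisimply, giving a *charge* grading $V=\bigoplus_{\lambda\in\mathfrak h^*}V^\lambda$. The subalgebra $U=V^0$ has integral conformal weights.

**(H)** The charge-zero part of $R_V/\mathfrak hR_V$ is finite-dimensional, where $R_V=V/C_2(V)$.

Geometrically, (H) says that every charge-zero function of positive degree on the associated variety $X_V=\operatorname{Specm}R_V$ vanishes on the zero locus of $\mathfrak h$.

A *generalized weight module* is a $V$-module $M=\bigoplus_{\mu,\Delta}M^\mu_{[\Delta]}$, graded by generalized eigenspaces of $\mathfrak h_{(0)}$ and $L(0)$, such that

- each $M^\mu_{[\Delta]}$ is finite-dimensional, and
- for each $\mu$, $M^\mu_{[\Delta]}=0$ when $\operatorname{Re}\Delta\ll0$.

It is a *weight module* if $\mathfrak h_{(0)}$ acts semisimply. Let $\mathcal E\subset\widehat{\mathcal E}$ be the categories of finitely generated weight modules and finitely generated generalized weight modules.

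**Theorem A.** *Assume* (V1), (V2) *and* (H).

1. *For $M\in\widehat{\mathcal E}$, every charge space $M^\mu$ is a $C_1$-cofinite $U$-module.*
2. *Every object of $\widehat{\mathcal E}$ has finite length. Both $\mathcal E$ and $\widehat{\mathcal E}$ are locally finite abelian categories closed under contragredients.*
3. *$\widehat{\mathcal E}$ has the braided tensor structure of Huang–Lepowsky–Zhang* [HLZ], *and $\mathcal E$ is a tensor subcategory. Both are rigid, with duals given by contragredients. If $V$ is $\mathbb Z$-graded, both are ribbon with twist $e^{2\pi iL(0)}$.*

**Theorem B.** *The following simple vertex operator algebras satisfy* (V1), (V2) *and* (H).

1. *$L_k(\mathfrak{sl}_2)$, for every non-integral admissible $k$.*
2. *$L_k(\mathfrak{sl}_3)$, for $k\in-\frac32+\mathbb Z_{\ge0}$.*
3. *$L_k(\mathfrak{sp}_{2n})$, for $n\ge2$ and $k\in-\frac12+\mathbb Z_{\ge0}$.*
4. *$W_k(\mathfrak{sl}_n,f_{\rm sub})$, for $n\ge3$ and every admissible $k$ with denominator at least $n-1$.*
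5. *$W_k(\mathfrak{so}_{2n+1},f_{\rm sub})$, for $n\ge2$ and every admissible $k$ with denominator at least $2n-1$.*

*The $W$-algebras carry their Dynkin conformal vectors. All these algebras are $\mathbb Z$-graded, except those in* (4) *with $n$ odd.*

The main theorem of [CMY1] is the assertion about $\mathcal E$ in case (1). To my knowledge, the assertion about $\widehat{\mathcal E}$ is new even there. So are Theorem A and its consequences in cases (2)–(5), apart from rational algebras and special levels related to $\beta\gamma$-systems and singlet algebras. Condition (H) does not hold for every admissible affine algebra; see the end of Section 7.

The proof needs no classification of modules, free field realization or fusion rule. Its two main steps are a uniform $C_1$-cofiniteness bound over $U$ (Section 3), and a growth argument that turns this bound into finite length (Section 5). The theorems of Huang and McRae are then applied to $U$-modules, and the result is induced to $V$.

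## 2. Preliminaries

We use two standard facts [LL, §4.5] about a vector $w$ in a $V$-module.

- **(F1)** The submodule generated by $w$ is spanned by the vectors $v_{(k)}w$.
- **(F2)** If $v\ne0$ and $w\neq0$, then $Y(v,z)w\ne0$. This uses the simplicity of $V$.

It follows that $Q=\{\lambda:V^\lambda\neq0\}$ is a free abelian group of finite rank, and that each $V^\lambda$ with $\lambda\in Q$ is a simple $U$-module. Fix a norm on $Q\otimes_{\mathbb Z}\mathbb R$.

By [Li1], $U\cong U'$. The nonzero intertwining operator of type $\binom{U}{V^\lambda\,V^{-\lambda}}$ therefore gives $(V^\lambda)'\cong V^{-\lambda}$.

The contragredient $M'=\bigoplus(M^\mu_{[\Delta]})^*$ is defined as in [FHL], reading $(-1)^{L(0)}$ as $e^{\pi iL(0)}$. It is a generalized weight module with $(M')^{-\mu}=(M^\mu)'$, and it is simple if $M$ is.

For a $U$-module $X$, let $C_1(X)$ be the span of the vectors $u_{(-1)}x$, with $u\in U$ homogeneous of positive weight. It contains $u_{(-k)}x$ for all such $u$ and all $k\geq1$. Put
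$$\operatorname{rk}X=\dim X/C_1(X).$$
Write $X_{\le n}$ for the sum of the conformal weight spaces with $\operatorname{Re}\Delta\le n$.

### Generators

Choose a finite strong generating set $\Gamma$ that contains a basis of $\mathfrak h$. Its elements are taken nonzero, of positive weight, and homogeneous for weight and charge. Write $\alpha_a$ for the charge of $a$.

By (F1), each $a\in\Gamma$ has a homogeneous *partner* $\bar a$ of positive weight and charge $-\alpha_a$ whose two-point function with $a$ is nonzero. That is, the vacuum coefficient of $Y(a,x)Y(\bar a,y)\mathbf 1$ is
$$c_a(x-y)^{-r_a},\qquad c_a\ne0 .$$
Being partners is a symmetric relation. We may therefore enlarge $\Gamma$ so that it contains a partner of each of its elements.

A *list* is a finite multiset of elements of $\Gamma$. It is *neutral* if it is nonempty and has total charge $0$.

**Lemma 2.1.** *There are finitely many minimal neutral lists. There is a constant $\kappa_0$ such that every list of total charge $\lambda$ is a disjoint union of minimal neutral lists and a remainder of length at most $\kappa_0(|\lambda|+1)$.*

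*Proof.* The first assertion is Dickson's lemma. Let $e$ bound the multiplicities in minimal neutral lists.

Remove minimal neutral lists until none remains. Let $x_a$ be the remaining multiplicities, and put $J=\{a:x_a\ge e\}$. There is no relation $\sum_{a\in J}t_a\alpha_a=0$ with real $t_a\ge0$ not all zero. Otherwise there would be an integral such relation, and hence a minimal neutral list inside the remainder.

By compactness, $|\sum_Jx_a\alpha_a|\ge\varepsilon\sum_Jx_a$ for some $\varepsilon>0$ depending only on $J$. There are finitely many possible $J$, and $x_a<e$ outside $J$. The bound follows. ∎

Let $K\ge1$ be an integer. A nonzero $w\in M^\mu_{[\Delta]}$ is *$K$-primary* if
$$h_{(0)}w=\mu(h)w,\qquad h_{(k)}w=0\quad(k>0),\qquad a_{(k)}w=0\quad(k\ge K)$$
for all $h\in\mathfrak h$ and $a\in\Gamma$.

**Lemma 2.2.** *Every $M\in\widehat{\mathcal E}$ has a finite filtration whose quotients are weight modules, each generated by a $K$-primary vector for some $K$.*

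*Proof.* The nilpotent parts of the $h_{(0)}$ are commuting $V$-module endomorphisms. They are nilpotent because $M$ is finitely generated. If $\mathfrak n$ is their span, the submodules $\mathfrak n^jM$ form a finite filtration with quotients in $\mathcal E$.

In an object of $\mathcal E$, each charge space is a lower-bounded module for a nondegenerate Heisenberg algebra, so it is generated by Heisenberg highest-weight vectors. Finitely many homogeneous such vectors therefore generate the object, and each is $K$-primary for large $K$. ∎

### The ring attached to a primary vector

Suppose $M$ is generated by a $K$-primary vector $w\in M^\mu_{[\Delta]}$. We use the module version of the standard filtration of [Li2]. Let $G_pM$ be the span of the vectors
$$a^1_{(k_1)}\cdots a^n_{(k_n)}w,\qquad a^i\in\Gamma,\quad k_i\in\mathbb Z,\quad \textstyle\sum_i\operatorname{wt}a^i\le p .$$
By strong generation, the modes of any $v\in V_q$ map $G_pM$ into $G_{p+q}M$. By the commutator formula, the modes of generators commute on $A=\operatorname{gr}M$. Since $A$ is cyclic, it is a quotient ring of the polynomial ring in the variables $a_{(k)}$, with $a\in\Gamma$ and $k<K$.

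The ring $A$ is graded by charge minus $\mu$, and by *level*, which means conformal weight minus $\Delta$. The variable $a_{(k)}$ has level $\operatorname{wt}a-k-1>-K$. Put
$$a(z)=\sum_{k<K}a_{(k)}z^{-k-1}\in z^{-K}A[[z]].$$
A normally ordered product of derivatives of generating fields acts on $A$ as the ordinary product of the corresponding series.

The assignment $a\mapsto a(z)$ defines a ring homomorphism
$$R_V\longrightarrow A((z)).\tag{2.1}$$
Indeed, suppose a polynomial of weight $p$ in $\Gamma$ vanishes in $R_V$. Its normally ordered lift is a sum of vectors $b_{(-2)}c$ with $\operatorname{wt}b+\operatorname{wt}c=p-1$. The modes of such a vector raise the filtration by at most $p-1$.

## 3. Uniform cofiniteness

**Proposition 3.1.** *For $K\ge1$ and $\lambda\in Q$ there is a number $B(K,\lambda)$ such that*
$$\operatorname{rk}M^{\mu+\lambda}\le B(K,\lambda)$$
*for every weight module $M$ generated by a $K$-primary vector $w$, where $\mu$ is the charge of $w$.*

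*Proof.* All constants in this proof are independent of $M$, $w$ and $\mu$.

A *neutral differential monomial* is a series
$$\partial^{k_1}b_1(z)\cdots\partial^{k_s}b_s(z)\in A((z)),$$
where $(b_1,\dots,b_s)$ is a neutral list. Let $I\subset A$ be the ideal generated by the coefficients of nonnegative powers of $z$ in these series. Put $\bar A=A/I$.

The generators of $I$ are the symbols of operators $u_{(-k)}$, with $k\ge1$ and $u\in U$ of positive weight. Hence the associated graded space of $M^{\mu+\lambda}/C_1(M^{\mu+\lambda})$ is a quotient of the charge-$\lambda$ part $\bar A^\lambda$.

**Step 1. Each neutral differential monomial is nilpotent in $\bar A((z))$, with exponent independent of $M$.**

For $h\in\mathfrak h$, the modes $h_{(k)}$ with $k\ge0$ vanish in $A$, because $h_{(k)}w\in\mathbb Cw$. The remaining modes lie in $I$. So (2.1) induces a homomorphism $R_V/\mathfrak hR_V\to\bar A((z))$. By (H), $(b_1(z)\cdots b_s(z))^{e_0}=0$ for some $e_0$ depending only on the list.

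In the ring of differential polynomials in $x_1,\dots,x_s$, let $\mathfrak r$ be the radical of the differential ideal generated by $(x_1\cdots x_s)^{e_0}$. In characteristic zero, $\mathfrak r$ is again a differential ideal. If $fg\in\mathfrak r$, then
$$(f\,\partial g)^2=f\,\partial g\,\partial(fg)-fg\,\partial f\,\partial g\in\mathfrak r,$$
so $f\,\partial g\in\mathfrak r$. Thus $\mathfrak r$ contains every $\partial^{k_1}x_1\cdots\partial^{k_s}x_s$, which proves the claim.

**Step 2. There is $n_0=n_0(K,\lambda)$ such that every monomial in the $a_{(k)}$ of charge $\lambda$ and length greater than $n_0$ vanishes in $\bar A$.**

By Lemma 2.1, it suffices to find, for each minimal neutral list $(b_1,\dots,b_s)$, an integer $N$ such that
$$\Phi=\prod_{j=1}^N\prod_{i=1}^s b_i(z_{ij})$$
vanishes over $\bar A$. Here the $z_{ij}$ are independent variables.

Put $d=sK$. By Step 1, choose $e$ so that each of the $(4d)^s$ series
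$$\partial^{k_1}b_1(z)\cdots\partial^{k_s}b_s(z),\qquad 0\le k_i<4d,\tag{3.1}$$
has $e$-th power zero. Take $N=(4d)^se+1$.

Let $\psi$ be a linear functional on $\bar A$ supported in one level. The series $F=\psi(\Phi)$ is homogeneous, and all its exponents are at least $-K$. So
$$P=F\prod_{i,j}z_{ij}^K$$
is a polynomial. We must show that $P=0$.

Choose one column $j_i$ for each $i$, and replace each of the $s$ variables $z_{ij_i}$ by $t+z_{ij_i}$. The expansion of $F$ at $t=\infty$ is obtained from
$$b_i(t+z)=\sum_{k\ge0}\frac{z^k}{k!}\,\partial^kb_i(t).$$
By the definition of $I$, it contains only negative powers of $t$. The translate of $P$ therefore has degree less than $d$ in $t$. Writing $\partial_{ij}=\partial/\partial z_{ij}$, this means
$$(\partial_{1j_1}+\dots+\partial_{sj_s})^dP=0 .$$
For $j\ge2$, the operator $D_{ij}=\partial_{ij}-\partial_{i,j-1}$ is the difference of two such sums. Hence
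$$D_{ij}^{2d}P=0.\tag{3.2}$$

Now apply to $F$ a derivative of order less than $4d$ in each variable, and set $z_{ij}=t$ for all $j\ge2$. Each of the last $N-1$ columns contributes one of the series (3.1). Some series occurs at least $e$ times, so the result is zero. By the Leibniz rule, every such derivative of $P$ vanishes on the affine subspace
$$\Lambda=\{z_{ij}=1\text{ for all }i\text{ and all }j\ge2\}.$$

Each $\partial_{ij}$ occurs in at most two of the operators $D_{i'j'}$. So $\prod D_{ij}^{k_{ij}}P$ vanishes on $\Lambda$ when all $k_{ij}<2d$. For all other exponents it is zero by (3.2). The directions of the $D_{ij}$ span a complement to the direction space of $\Lambda$, so Taylor's formula gives $P=0$.

It follows that $M^{\mu+\lambda}/C_1(M^{\mu+\lambda})$ is spanned by the vectors
$$a^1_{(k_1)}\cdots a^n_{(k_n)}w,\qquad n\le n_0,\quad k_i<K,\quad\textstyle\sum_i\alpha_{a^i}=\lambda.\tag{3.3}$$

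**Step 3. Vectors (3.3) of sufficiently high level lie in $C_1(M^{\mu+\lambda})$.**

Fix $a^1,\dots,a^n$ with $1\le n\le n_0$. Let $\phi$ be a functional on $M^{\mu+\lambda}$ that is supported in level $\ell$ and vanishes on $C_1(M^{\mu+\lambda})$. Put $a=a^1$, and consider the rational functions
$$F(z)=\phi\big(Y(a^1,z_1)\cdots Y(a^n,z_n)w\big),$$
$$G(x,y,z)=\phi\big(Y(a,x)Y(\bar a,y)Y(a^1,z_1)\cdots Y(a^n,z_n)w\big).$$
The function $F$ is homogeneous of degree $\ell-\sum_i\operatorname{wt}a^i$.

Let $L$ bound the orders of locality among the generators. Let $\Pi_m$ be the polynomial $\prod_i t_i^K\prod_{i<j}(t_i-t_j)^L$ in $m$ variables. Then $F\,\Pi_n$ and $G\,\Pi_{n+2}$ are polynomials. Put $\delta=\deg\Pi_{n+2}$.

By associativity, the expansion of $G(t+\epsilon,t,z)$ at $t=\infty$ is
$$\sum_k\epsilon^{-k-1}\,\phi\big(Y(a_{(k)}\bar a,t)\,Y(a^1,z_1)\cdots Y(a^n,z_n)w\big).$$
Each $a_{(k)}\bar a$ lies in $U$. If it has positive weight, it contributes only negative powers of $t$, because $\phi$ kills $C_1(M^{\mu+\lambda})$. Therefore
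$$\lim_{t\to\infty}G(x+t,y+t,z)=c_a(x-y)^{-r_a}F(z).\tag{3.4}$$
By locality, $G$ is symmetric in $x$ and $z_1$. So $G$ also stays bounded when $z_1$ and $y$ are translated to infinity together.

Replace the variable $y$ by $p=x+z_1-y$. Write $G=\widetilde P/\widetilde\Pi$ in the variables $x,p,z$, where $\widetilde\Pi$ is the transform of $\Pi_{n+2}$.

Letting $z_1\to\infty$ with the other new variables fixed translates $z_1$ and $y$ together. Hence $\deg_{z_1}\widetilde P\le\delta$.

Letting $x\to\infty$ translates $x$ and $y$ together. By (3.4), the limit is $c_a(p-z_1)^{-r_a}F(z)$. This limit is also the ratio of the coefficients of $x^m$ in $\widetilde P$ and $\widetilde\Pi$, where $m=\deg_x\widetilde\Pi$. As a rational function of $z_1$ it therefore has degree at most $\delta$. Thus
$$\deg_{z_1}F\le\delta+r_a .$$

The same argument applies to every $z_i$. So the polynomial $F\,\Pi_n$ has degree at most $2\delta+\max_{b\in\Gamma}r_b$ in each variable. By homogeneity, $F=0$ once $\ell$ exceeds a constant $\ell_0(K,\lambda)$. This proves the claim.

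Finally, the number of expressions (3.3) of level at most $\ell_0$ is finite and depends only on $K$ and $\lambda$. Take $B(K,\lambda)$ to be this number. ∎

Extensions of $C_1$-cofinite modules are $C_1$-cofinite. So Lemma 2.2 and Proposition 3.1 prove Theorem A(1).

## 4. A dimension inequality

Let $\mathcal C$ be the category of $C_1$-cofinite grading-restricted generalized $U$-modules. Its objects $X$ are finitely generated, and $\dim X_{\le n}<\infty$ for all $n$.

Call an intertwining operator $\mathcal Y$ of type $\binom{Z}{X\,Y}$ *surjective* if the homogeneous components of the vectors $\mathcal Y(x,1)y$ span $Z$. The first inequality below is Nahm's [Na]; see also [Mi]. We need the second, graded version as well.

**Lemma 4.1.** *Let $X,Y,Z\in\mathcal C$ admit a surjective intertwining operator of type $\binom Z{X\,Y}$. Then*
$$\operatorname{rk}Z\le\operatorname{rk}X\cdot\operatorname{rk}Y.$$
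*Moreover, there is a constant $c$ such that, for all real $n$,*
$$\dim Z_{\le n}\le\operatorname{rk}X\cdot\dim Y_{\le n+c}.$$

*Proof.* Choose graded complements $X_0$ and $Y_0$ to $C_1(X)$ and $C_1(Y)$, with homogeneous bases. For homogeneous vectors put $\deg=\lfloor\operatorname{Re}\operatorname{wt}\rfloor$.

A *word* is an operator $m=u^1_{(-k_1)}\cdots u^l_{(-k_l)}$, with $k_i\ge1$ and $u^i\in U$ homogeneous of positive weight. Its *order* is $o(m)=\sum_i\operatorname{wt}u^i$.

Fix $n$ and identify $Z_{\le n}$ with $Z/Z_{>n}$, on which words act. Let $x\cdot y$ be the image of $\mathcal Y(x,1)y$ in this space. The span of the vectors $x\cdot y$ is $L(0)$-stable, so it is all of $Z_{\le n}$. The Jacobi identity gives
$$(u_{(-1)}x)\cdot y=\sum_{i\ge0}u_{(-1-i)}(x\cdot y)+\sum_{i\ge0}x\cdot u_{(i)}y,\tag{4.1}$$
$$x\cdot u_{(-k)}y=u_{(-k)}(x\cdot y)-\sum_{i\ge0}\binom{-k}{i}(u_{(i)}x)\cdot y.\tag{4.2}$$
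All these sums are finite in $Z_{\le n}$.

Let $E_p$ be the span of the vectors $m(x\cdot y)$ with $o(m)+\deg x+\deg y\le p$. It is zero for $p\ll0$.

By (4.1), (4.2) and induction on $\deg x+\deg y$, the space $E_p$ is already spanned by such vectors with $x\in X_0$ and $y\in Y_0$. Those with $m\ne1$ lie in $C_1(Z)$. Since $n$ is arbitrary, this proves the first inequality.

Induction on the length of $m$, using (4.2), gives
$$x\cdot my\equiv m(x\cdot y)\pmod{E_{p-1}},\qquad p=o(m)+\deg x+\deg y,\tag{4.3}$$
for all homogeneous $x$ and $y$.

Let $Y^{(q)}$ be the span of the vectors $my$, where $y$ is a basis vector of $Y_0$ and $o(m)+\deg y\le q$. These spaces exhaust $Y$. Choose a set $\mathcal B$ of pairs $(m,y)$ such that, for every $q$, the vectors $my$ with $(m,y)\in\mathcal B$ and $o(m)+\deg y\le q$ form a basis of $Y^{(q)}$.

By (4.3) and induction on $p$, the space $Z_{\le n}$ is spanned by the vectors $m(x\cdot y)$, where $x$ is a basis vector of $X_0$ and $(m,y)\in\mathcal B$. The weights of $Z$ are bounded below. So such a vector is zero unless $my\in Y_{\le n+c}$, for a constant $c$ independent of $n$. Counting these vectors proves the second inequality. ∎

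## 5. Finite length

By Lemma 2.2, it suffices to treat a weight module $M$ generated by a $K$-primary vector of charge $\mu$.

**Lemma 5.1.** *There is a number $B$, depending only on $M$, such that every simple subquotient $S$ of $M$ has a charge $\nu\in\mu+Q$ with $\operatorname{rk}\big((S^\nu)'\big)\le B$.*

*Proof.* Consider the monomials in $A$ whose underlying list is minimal neutral. Only finitely many have negative level, since each variable has level greater than $-K$. Each of these is nilpotent, because the levels of $A^0=\operatorname{gr}M^\mu$ are bounded below.

Now factor any nonzero monomial of charge $\lambda$ as in Lemma 2.1. The total level of its minimal neutral factors is bounded below by a constant. Its remainder has level at least $-K\kappa_0(|\lambda|+1)$. Hence there is $\kappa>0$ such that all levels in $M^{\mu+\lambda}$ are at least $-\kappa(|\lambda|+1)$.

By (F2), $S^{\mu+\lambda}\ne0$ for all $\lambda\in Q$. Let $\ell(\lambda)$ be its lowest level. The function $\ell(\lambda)+(\kappa+1)|\lambda|$ tends to infinity with $|\lambda|$, so it attains its minimum at some $\lambda_0$. As in Ekeland's variational principle, we obtain
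$$\ell(\lambda_0+\alpha)\ge\ell(\lambda_0)-(\kappa+1)|\alpha|\qquad(\alpha\in Q).$$

Put $\nu=\mu+\lambda_0$. A nonzero vector of lowest weight in $(S')^{-\nu}=(S^\nu)'$ is killed by the positive Heisenberg modes. By the last inequality, it is also killed by $a_{(k)}$ whenever $k\ge\operatorname{wt}a+(\kappa+1)|\alpha_a|$.

This vector is therefore $K'$-primary, with $K'$ independent of $S$. It generates the simple module $S'$. By Proposition 3.1 we may take $B=B(K',0)$. ∎

*Proof of Theorem A(2).* Put $D_\lambda(n)=\dim V^\lambda_{\le n}$. Since $(V^\lambda)'\cong V^{-\lambda}$, we have $D_\lambda=D_{-\lambda}$. Below, $c$ denotes various constants independent of $n$.

By (F1) and skew-symmetry, there is a surjective intertwining operator of type $\binom{M^{\mu+\lambda}}{M^\mu\;V^\lambda}$. Lemma 4.1 gives
$$\dim M^{\mu+\lambda}_{\le n}\le\operatorname{rk}M^\mu\cdot D_\lambda(n+c).\tag{5.1}$$

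Let $S$ and $\nu$ be as in Lemma 5.1, and let $\gamma\in Q$. By (F2), the action of $V$ gives a nonzero intertwining operator of type $\binom{S^\nu}{V^{-\gamma}\;S^{\nu+\gamma}}$. The symmetries of intertwining operators [FHL, HLZ] turn it into a nonzero one of type $\binom{V^\gamma}{(S^\nu)'\;S^{\nu+\gamma}}$. The latter is surjective because $V^\gamma$ is simple. All three modules lie in $\mathcal C$ by Theorem A(1), so Lemma 4.1 gives
$$D_\gamma(n)\le B\dim S^{\nu+\gamma}_{\le n+c}.\tag{5.2}$$

Take any chain $0=M_0\subsetneq\dots\subsetneq M_l=M$. Choose a simple subquotient $S_i$ of each $M_i/M_{i-1}$. Let $\nu_i$ be given by Lemma 5.1, and put
$$\beta_i=\mu-\nu_i,\qquad \rho=B\cdot\operatorname{rk}M^\mu.$$
Sum (5.2) over $i$ with $\gamma=\lambda+\beta_i$, and apply (5.1). For every $\lambda\in Q$ this gives
$$\sum_{i=1}^lD_{\lambda+\beta_i}(n)\le\rho\,D_\lambda(n+c).$$
Because $D_\lambda=D_{-\lambda}$, the same inequality holds with every $\beta_i$ replaced by $-\beta_i$.

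We now count closed walks, as in Kesten's criterion for amenability. Applying each of the two inequalities $j$ times gives
$$\sum_{\mathbf i,\mathbf i'\in\{1,\dots,l\}^j}D_{\beta_{\mathbf i}-\beta_{\mathbf i'}}(n)\le\rho^{2j}D_0(n+c_j),\qquad\beta_{\mathbf i}=\beta_{i_1}+\dots+\beta_{i_j},$$
where $c_j>0$ is independent of $n$. The sums $\beta_{\mathbf i}$ take at most $(j+1)^l$ values. By Cauchy–Schwarz, at least $l^{2j}(j+1)^{-l}$ pairs satisfy $\beta_{\mathbf i}=\beta_{\mathbf i'}$. Therefore
$$l^{2j}(j+1)^{-l}D_0(n)\le\rho^{2j}D_0(n+c_j)\qquad\text{for all }n .$$

Finite strong generation implies that $D_0$ grows subexponentially. Hence $l^{2j}(j+1)^{-l}\le\rho^{2j}$. Letting $j\to\infty$ gives $l\le\rho$, so $M$ has finite length.

Consequently, submodules and contragredients of objects of $\widehat{\mathcal E}$ are finitely generated. Morphism spaces are finite-dimensional, because each object is generated by finitely many finite-dimensional spaces $M^\mu_{[\Delta]}$. ∎

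## 6. Tensor structure and rigidity

We use three results from the literature.

**(T1)** [Hu] The category $\mathcal C$ has the vertex and braided monoidal structures of [HLZ], with twist $e^{2\pi iL(0)}$. It is not assumed to be abelian.

**(T2)** [McR, Theorem 1.1] Let $\mathcal D$ be a linear abelian pivotal braided r-category with simple unit and duality functor $D$. If
$$\dim\operatorname{Hom}\big((DX)^{\otimes n}\otimes X^{\otimes n},\mathbf 1\big)<n!$$
for some $n\ge1$, then $X$ is rigid with dual $DX$.

**(T3)** [CMY3, CKM] Let $\mathcal D$ be a category of finitely generated grading-restricted generalized $U$-modules with the following properties:

- it contains $U$ and is closed under submodules, quotients and finite direct sums;
- it has the tensor structure of [HLZ];
- the image of any intertwining operator from two objects of $\mathcal D$ into an object of $\operatorname{Ind}\mathcal D$ lies in $\mathcal D$.

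If $V\in\operatorname{Ind}\mathcal D$, then the $V$-modules in $\operatorname{Ind}\mathcal D$ have the braided tensor structure of [HLZ]. Induction $X\mapsto V\boxtimes X$ is a braided monoidal functor into this category from the objects of $\mathcal D$ that have trivial monodromy with $V$.

The next lemma is the dictionary of [HKL]. We recall its proof to show that it does not require $\mathcal C$ to be abelian; see [MN] for a general treatment of direct sums in that setting.

**Lemma 6.1.** *The vertex operators of $V$ give unital, associative and commutative multiplication morphisms $V^\alpha\boxtimes V^\beta\to V^{\alpha+\beta}$ in $\mathcal C$.*

*Given $P_\lambda\in\mathcal C$ for $\lambda\in Q$, the $Q$-graded $V$-module structures on $\bigoplus_\lambda P_\lambda$ extending the action of $U$ correspond to families of morphisms $V^\alpha\boxtimes P_\lambda\to P_{\alpha+\lambda}$ that are unital, associative and invariant under monodromy.*

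*Proof.* Morphisms out of a tensor product are intertwining operators. By the definitions of the constraints in [HLZ], associativity of the morphisms means equality of products and iterates. Commutativity means skew-symmetry. Invariance under monodromy means that only integral powers of the variable occur, without logarithms. Thus $V$ and its modules give morphisms as stated.

Conversely, let $Y_P$ be the operators given by such a family. For homogeneous vectors, $\langle p',Y_P(a,z)Y_P(b,1)p\rangle$ extends to a multivalued analytic function on $\mathbb C\setminus\{0,1\}$. By associativity and the skew-symmetry of $V$, its expansions at $\infty$, $1$ and $0$ are the product, the iterate and the reversed product. Each is a Laurent series with finite principal part. The function is therefore rational, and the Jacobi identity follows as in [FHL]. ∎

The following simple current property is known when an abelian tensor category is available [CKLR].

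**Lemma 6.2.** *For $M\in\widehat{\mathcal E}$, the action maps $\sigma_{\lambda,\mu}:V^\lambda\boxtimes M^\mu\to M^{\mu+\lambda}$ are isomorphisms. Hence $M^\mu$ has trivial monodromy with every $V^\lambda$.*

*Proof.* Put $E=V^\lambda\boxtimes V^{-\lambda}$, and let $m:E\to U$ be the multiplication, which is surjective.

On $V^\lambda\boxtimes V^{-\lambda}\boxtimes V^\lambda\boxtimes V^{-\lambda}$, multiplying the first, the middle or the last pair of factors gives the same morphism to $E$, by associativity. Thus $m\boxtimes1=1\boxtimes m$ as morphisms $E\boxtimes E\to E$. In terms of intertwining operators,
$$Y_E(m(e_1),z)e_2=e^{zL(-1)}Y_E(m(e_2),-z)e_1 .$$
Choose $e_1$ with $m(e_1)=\mathbf 1$. Then $m(e_2)=0$ implies $e_2=0$. So $m$ is an isomorphism, and every $V^\lambda$ is invertible.

By associativity, $\sigma_{-\lambda,\mu+\lambda}\circ(1\boxtimes\sigma_{\lambda,\mu})$ is now an isomorphism for all $\lambda$ and $\mu$. Hence every action map is a split epimorphism. Since $V^{-\lambda}\boxtimes-$ is an equivalence, every action map is also a split monomorphism.

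The last assertion follows because $\sigma_{\lambda,\mu}$ is invariant under monodromy. ∎

Let $\mathcal D\subset\mathcal C$ be the full subcategory of finite direct sums of the modules $M^\mu$, for $M\in\widehat{\mathcal E}$. Write
$$\mathcal F(X)=\bigoplus_{\lambda\in Q}V^\lambda\boxtimes X.$$

**Proposition 6.3.** *$\mathcal D$ is closed under submodules, quotients, contragredients and $\boxtimes$. It is a ribbon category with duals given by contragredients.*

*Proof.* Any submodule of an object of $\mathcal D$ splits according to charge. If $X\subset M^\mu$ is a $U$-submodule, (F1) gives $X=(V\cdot X)^\mu$. Thus $X$ and $M^\mu/X$ lie in $\mathcal D$. Also $(M^\mu)'=(M')^{-\mu}$ lies in $\mathcal D$. Both assertions use Theorem A(2).

Now let $X=M^\mu\boxtimes N^\nu$. By Lemma 6.2 and the hexagon axioms, each $V^\lambda\boxtimes X$ has trivial monodromy with every $V^\alpha$. By Lemma 6.1, multiplication in the first factor makes $\mathcal F(X)$ a $V$-module.

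The operators $h_{(0)}$ act as derivations on intertwining operators, so $V^\lambda\boxtimes X$ has generalized charge $\lambda+\mu+\nu$. Each of these summands lies in $\mathcal C$. Moreover, $\mathcal F(X)$ is generated by the finitely generated $U$-module $X$. Hence $\mathcal F(X)\in\widehat{\mathcal E}$, and $X=\mathcal F(X)^{\mu+\nu}\in\mathcal D$. If $M,N\in\mathcal E$, the same argument gives $\mathcal F(X)\in\mathcal E$.

So $\mathcal D$ is an abelian braided monoidal category closed under contragredients, with simple unit $U\cong U'$. By [ALSW, Theorem 2.12], it is a ribbon r-category with $DX=X'$. In particular it is pivotal.

Any nonzero morphism $Z\to U$ is surjective, so it induces a nonzero map $Z/C_1(Z)\to U/C_1(U)=\mathbb C$. Thus $\dim\operatorname{Hom}(Z,U)\le\operatorname{rk}Z$. By Lemma 4.1,
$$\dim\operatorname{Hom}\big((X')^{\boxtimes n}\boxtimes X^{\boxtimes n},U\big)\le(\operatorname{rk}X'\cdot\operatorname{rk}X)^n<n!$$
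for every $X\in\mathcal D$ and all large $n$. Now (T2) gives rigidity. ∎

*Proof of Theorem A(3).* The image of an intertwining operator from two objects of $\mathcal D$ into an object of $\operatorname{Ind}\mathcal D$ lies in $\mathcal C$, by [Mi] and [CMY3, §2]. It is therefore finitely generated, so it lies in $\mathcal D$. Thus (T3) applies.

Every object of $\widehat{\mathcal E}$ is a finite direct sum of modules $M$ whose charges lie in a single coset $\mu+Q$. For such $M$, Lemma 6.2 gives $M\cong\mathcal F(M^\mu)$. So the objects of $\widehat{\mathcal E}$ are exactly the modules induced from $\mathcal D$.

Since $\mathcal F$ is monoidal, $\widehat{\mathcal E}$ is a full tensor subcategory of the $V$-modules in $\operatorname{Ind}\mathcal D$. The proof of Proposition 6.3 shows that $\mathcal E$ is closed under tensor products as well.

Monoidal functors preserve duals. So $\mathcal F(M^\mu)$ has dual $\mathcal F((M^\mu)')\cong M'$, and both categories are rigid.

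If $V$ is $\mathbb Z$-graded, then $\theta=e^{2\pi iL(0)}$ is a natural automorphism of $V$-modules. We have $\theta_{\mathcal F(X)}=\mathcal F(\theta_X)$, since both are $V$-module maps and they agree on the generating subspace $X$. The balancing and ribbon identities therefore pass from $\mathcal D$ to $\widehat{\mathcal E}$. ∎

## 7. Proof of Theorem B

The charge-zero part of $R_V$ is generated by the finitely many monomials attached to minimal neutral lists. By the Nullstellensatz, (H) holds if all neutral monomials vanish on $X_V\cap\{\mathfrak h=0\}$.

We use Arakawa's description of associated varieties [Ar]. Let $k$ be admissible for $\mathfrak g$ with denominator $v$, and let $r^\vee$ be the lacing number. Then
$$X_{L_k(\mathfrak g)}=\begin{cases}\{x:(\operatorname{ad}x)^{2v}=0\}&\text{if }\gcd(v,r^\vee)=1,\\ \{x:\pi_{\theta_s}(x)^{2v/r^\vee}=0\}&\text{otherwise.}\end{cases}$$
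Here $\pi_{\theta_s}$ is the irreducible representation whose highest weight is the highest short root.

If $f\in X_{L_k(\mathfrak g)}$, the Drinfeld–Sokolov reduction of $L_k(\mathfrak g)$ is a nonzero quotient of $W^k(\mathfrak g,f)$. Its associated variety is $X_{L_k(\mathfrak g)}\cap\mathcal S_f$, where $\mathcal S_f=f+\mathfrak g^e$ is the Slodowy slice. In particular, $X_{W_k(\mathfrak g,f)}$ consists of nilpotent elements of $\mathcal S_f$.

**Cases (1)–(3).** Let $\mathfrak h$ be a Cartan subalgebra. Conditions (V1) and (V2) are standard, since $k\ne0$. The levels in (2) and (3) are the admissible levels with $v=2$. In all three cases, the formula above shows that $X_V$ is the closure of the minimal nilpotent orbit.

In type $A$, this closure consists of the traceless matrices $(p_iq_j)$. In type $C$, it consists of the squares of vectors $(p,q)\in\mathbb C^{2n}$ in $S^2\mathbb C^{2n}\cong\mathfrak{sp}_{2n}$.

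In both types, the equations $\mathfrak h=0$ say that $p_iq_i=0$ for all $i$. Every neutral monomial is a product of such factors $p_iq_i$. So (H) holds.

**Cases (4) and (5).** The conditions on $v$ say exactly that $f=f_{\rm sub}$ lies in $X_{L_k(\mathfrak g)}$. For the Dynkin grading, $V=W_k(\mathfrak g,f)$ is self-dual [AvE, §6], so (V1) holds.

The strong generators are a field $J$ of weight $1$, further charge-zero fields of integral weights at least $2$, and two fields $G^\pm$ of opposite nonzero charges. The fields $G^\pm$ have weight $n/2$ in type $A$ and weight $n$ in type $B$. Hence $U=\ker J_{(0)}$ is $\mathbb Z$-graded. Its invariant form is nondegenerate on $\mathfrak h=U_1=\mathbb CJ$, which gives (V2).

Decompose the natural representation under the $\mathfrak{sl}_2$-triple as $E\oplus E_0$. The summand $E$ is irreducible, of dimension $d=n-1$ in type $A$ and $d=2n-1$ in type $B$. The summand $E_0$ is trivial, of dimension $1$ or $2$ respectively. A point of $\mathcal S_f$ with $J=0$ has the form
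$$x=\begin{pmatrix}y&b\\c&0\end{pmatrix},\qquad y=f+\sum_{j\ge1}y_je^j,\qquad bc=\eta\,G^+G^-\,e^{d-1}.$$
Here the $y_j$ are the remaining charge-zero coordinates, $G^\pm$ are the charged coordinates, and $\eta$ is a nonzero constant.

In a weight basis of $E$, the matrix $y$ has fixed nonzero subdiagonal entries and zeros below them. The matrix $e^{d-1}$ is supported in the upper right corner. Therefore
$$\det(t-x)=t^{\dim E_0}\det(t-y-t^{-1}bc)=t^{\dim E_0-1}\big(t\det(t-y)-\eta'G^+G^-\big)$$
for a constant $\eta'\ne0$.

If $x$ is nilpotent, it follows that $G^+G^-=0$ and that $y$ is nilpotent. The Kostant slice of $\mathfrak{gl}(E)$ meets the nilpotent cone only in $f$, so all $y_j$ vanish. Thus every neutral monomial vanishes at $x$, and (H) holds. ∎

**Remark.** Condition (H) fails for $L_k(\mathfrak{sl}_3)$ at admissible levels with $v\ge3$. There $X_V$ is the whole nilpotent cone. It contains the matrix $x=E_{12}+E_{21}+E_{13}-E_{31}$, which has zero diagonal and $x_{12}x_{21}\ne0$. Theorem A makes no claim in that case.

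## References

- [ACK] T. Arakawa, T. Creutzig, K. Kawasetsu, *Weight representations of affine Kac–Moody algebras and small quantum groups*, arXiv:2311.10233.
- [ALSW] R. Allen, S. Lentner, C. Schweigert, S. Wood, *Duality structures for module categories of vertex operator algebras and the Feigin Fuchs boson*, arXiv:2107.05718.
- [Ar] T. Arakawa, *Associated varieties of modules over Kac–Moody algebras and $C_2$-cofiniteness of W-algebras*, Int. Math. Res. Not. (2015).
- [AvE] T. Arakawa, J. van Ekeren, *Rationality and fusion rules of exceptional W-algebras*, J. Eur. Math. Soc. 25 (2023).
- [AW] R. Allen, S. Wood, *Bosonic ghostbusting: the bosonic ghost vertex algebra admits a logarithmic module category with rigid fusion*, Comm. Math. Phys. 390 (2022).
- [CKLR] T. Creutzig, S. Kanade, A. Linshaw, D. Ridout, *Schur–Weyl duality for Heisenberg cosets*, Transform. Groups 24 (2019).
- [CKM] T. Creutzig, S. Kanade, R. McRae, *Tensor categories for vertex operator superalgebra extensions*, Mem. Amer. Math. Soc. 295 (2024).
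- [CL] T. Creutzig, S. Lentner, *Affine $\mathfrak{sl}_2$ at admissible levels and quantum $\mathfrak{sl}_{2|1}$*, arXiv:2609.12895.
- [CMY1] T. Creutzig, R. McRae, J. Yang, *Ribbon categories of weight modules for affine $\mathfrak{sl}_2$ at admissible levels*, arXiv, November 2024.
- [CMY2] T. Creutzig, R. McRae, J. Yang, *Rigid tensor structure on big module categories for some W-(super)algebras in type A*, arXiv:2210.04678.
- [CMY3] T. Creutzig, R. McRae, J. Yang, *Direct limit completions of vertex tensor categories*, arXiv:2006.09711.
- [Cr1] T. Creutzig, *Tensor categories of weight modules of $\widehat{\mathfrak{sl}}_2$ at admissible level*, arXiv:2311.10240.
- [Cr2] T. Creutzig, *Resolving Verlinde's formula of logarithmic CFT*, arXiv:2411.11383.
- [EP] P. Etingof, D. Penneys, *Rigidity of non-negligible objects of moderate growth in braided categories*, arXiv:2412.17681.
- [FHL] I. Frenkel, Y.-Z. Huang, J. Lepowsky, *On axiomatic approaches to vertex operator algebras and modules*, Mem. Amer. Math. Soc. 104 (1993).
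- [HKL] Y.-Z. Huang, A. Kirillov Jr., J. Lepowsky, *Braided tensor categories and extensions of vertex operator algebras*, arXiv:1406.3420.
- [HLZ] Y.-Z. Huang, J. Lepowsky, L. Zhang, *Logarithmic tensor category theory*, Parts I–VIII.
- [Hu] Y.-Z. Huang, *$C_1$-cofiniteness and vertex algebraic braided tensor categories*, arXiv:2509.10737.
- [Li1] H. Li, *Symmetric invariant bilinear forms on vertex operator algebras*, J. Pure Appl. Algebra 96 (1994).
- [Li2] H. Li, *Vertex algebras and vertex Poisson algebras*, Commun. Contemp. Math. 6 (2004).
- [LL] J. Lepowsky, H. Li, *Introduction to Vertex Operator Algebras and Their Representations*, Birkhäuser, 2004.
- [McR] R. McRae, *Rigidity for pivotal braided r-categories of moderate growth and applications to vertex operator algebras*, arXiv:2611.17732.
- [Mi] M. Miyamoto, *$C_1$-cofiniteness and fusion products for vertex operator algebras*, arXiv:1305.3008.
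- [MN] R. McRae, C. Negron, *Cocompletions for non-abelian vertex tensor categories*, arXiv:2606.07987.
- [Na] W. Nahm, *Quasi-rational fusion products*, Internat. J. Modern Phys. B 8 (1994).
- [NORW] H. Nakano, F. Orosz Hunziker, A. Ros Camacho, S. Wood, *Fusion rules and rigidity for weight modules over the simple admissible affine $\mathfrak{sl}(2)$ and $\mathcal N=2$ superconformal vertex operator superalgebras*, arXiv:2411.11387.
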